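\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\newcommand{\wt}{\mathrm{wt}}
\newcommand{\arm}{\mathrm{arm}}
\newcommand{\leg}{\mathrm{leg}}
\newcommand{\maj}{\mathrm{maj}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\coinv}{\mathrm{coinv}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Cy}{\mathscr{C}}
\newcommand{\Fi}{\mathscr{F}}
\newcommand{\Gi}{\mathscr{G}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[A two-parameter RSK correspondence]{A two-parameter RSK correspondence: strings on the twisted cylinder, Greene invariants and applications to Macdonald polynomials}
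\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Imamura, Mucciconi and Sasamoto obtained from the skew RSK dynamics a bijective proof of the Cauchy identity for $q$-Whittaker polynomials, and with Scrimshaw they treated transformed Hall--Littlewood polynomials. We construct a bijection for the common generalization, the Cauchy identity for modified Macdonald polynomials with both parameters free. It sends an array $M_{i,j}(k,l)$ of non-negative integers to two Haglund--Haiman--Loehr fillings of the same shape, together with two integers per cell weighted by the two hooks of that cell. The algorithm is built from one involution on pairs of lattice paths. It involves no signs and runs in polynomial time. At $t=0$ the shape it produces is the Greene invariant of the skew RSK dynamics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The goal of this paper}

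The Robinson--Schensted--Knuth (RSK) correspondence explains the Cauchy identity for Schur polynomials by matching integer matrices with pairs of tableaux. Imamura, Mucciconi and Sasamoto \cite{IMS} found an analogue for the $q$-Whittaker polynomials $\mathscr P_\mu(x;q)$. Their main theorem is a bijection $\Upsilon$ from pairs of skew tableaux to quadruples $(V,W;\kappa;\nu)$. The partition $\nu$ can be split off by the correspondence of Sagan and Stanley \cite{SS}. What remains is a bijection $\tilde\Upsilon$ from arrays $M_{i,j}(k)$ to triples $(V,W;\kappa)$, which proves
\begin{equation}\label{eq:qW}
\sum_\mu \frac{\mathscr P_\mu(x;q)\,\mathscr P_\mu(y;q)}{\prod_{i}(q;q)_{\mu_i-\mu_{i+1}}}
=\prod_{i,j=1}^n\prod_{k\ge0}\frac1{1-q^kx_iy_j}.
\end{equation}
Recently the same authors and Scrimshaw \cite{IMSS} used column insertion to prove bijectively the Cauchy identity for transformed Hall--Littlewood polynomials.

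These two identities are the cases $t=0$ and $q=0$ of a single one. Let $H_\mu(x;q,t)=J_\mu[X/(1-t);q,t]$ be the modified Macdonald polynomial. After a plethystic substitution, Macdonald's Cauchy identity \cite[Chapter VI]{Mac} reads
\begin{equation}\label{eq:cauchy}
\sum_\mu\frac{H_\mu(x;q,t)\,H_\mu(y;q,t)}
{\prod_{z\in\mu}\bigl(1-q^{\arm(z)+1}t^{\leg(z)}\bigr)\bigl(1-q^{\arm(z)}t^{\leg(z)+1}\bigr)}
=\prod_{i,j=1}^n\prod_{k,l\ge0}\frac1{1-q^kt^lx_iy_j}.
\end{equation}
By the formula of Haglund, Haiman and Loehr \cite{HHL05}, both sides are generating functions of explicit sets. \emph{The goal of this paper is to construct a direct bijection between these two sets, for general $q$ and $t$.}

The two-parameter correspondences we know of are probabilistic. Following randomized algorithms with one parameter \cite{MP,BM}, Aigner and Frieden \cite{AF} treated the square-free part of the Macdonald Cauchy identity, and Frieden and Schreier-Aigner \cite{FS} treated the dual identity. A full lift of RSK to Macdonald polynomials is listed as open in \cite{SV}. Those works concern the unmodified polynomials, whose weights are rational functions. The form \eqref{eq:cauchy} is the one in which a deterministic answer can be expected.

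The mere existence of a bijection follows from \eqref{eq:cauchy}, and signed arguments can be converted into bijections, as was done for the $q,t$-symmetry of Macdonald polynomials in \cite{Loe}. We ask for more. The map should be free of cancellations, it should be efficiently computable, and it should retain the Greene invariants of \cite{IMS} at $t=0$.

\subsection{An example and emerging questions}\label{subs:example}

Take $n=1$ and $q=0$, and write $\mathsf n(\mu)=\sum_i(i-1)\mu_i$. In degree $N$, identity \eqref{eq:cauchy} becomes Hall's identity
\[
\frac1{(t;t)_N}=\sum_{\mu\vdash N}\frac{t^{2\mathsf n(\mu)}}{\prod_r(t;t)_{m_r(\mu)}}.
\]
The left hand side counts multisets of $N$ non-negative integers. From such a multiset we build a list $\alpha$, starting from the empty list. For $l=0,1,2,\dots$ we put a $0$ in front of the list, and then apply
\[
(\alpha_1,\dots,\alpha_{l+1})\longmapsto(\alpha_{l+1}+1,\alpha_1,\dots,\alpha_l)
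\]
once for each copy of $l$. The multiset $\{0,1,1,3\}$ gives
\[
(0)\mapsto(1),\qquad (0,1)\mapsto(2,0)\mapsto(1,2),\qquad (0,1,2),\qquad (0,0,1,2)\mapsto(3,0,0,1).
\]
The final list sorts to $\mu=(3,1)$ and has three inversions. The total $0+1+1+3$ equals $2\mathsf n(\mu)+\inv(\alpha)$.

In the general case each entry $\alpha_i$ is replaced by an up-right path on a cylinder carrying $\alpha_i$ beads. We call such a path a \emph{string}. Moving an entry from one end of the list to the other is then no longer trivial.

\begin{question}
How can one string be moved past another without changing the weight?
\end{question}
\begin{question}
How can fillings and hooks be read from a list of strings?
\end{question}
\begin{question}
What does the partition formed by the lengths of the strings record?
\end{question}

The first two questions are answered by the same involution, which we call the \emph{flip}. We answer the third at $t=0$.

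\subsection{Results, ideas and tools, and applications}

The statistics in the following statement are defined in Section \ref{sec:prelim}.

\begin{theorem}[Theorem \ref{thm:main} in the text]\label{thm:intro}
There is an explicit bijection $\Upsilon_{q,t}:M\mapsto(V,W;\kappa)$ from finitely supported arrays $(M_{i,j}(k,l):1\le i,j\le n,\ k,l\ge0)$ of non-negative integers to triples such that:
\begin{enumerate}
\item[(i)] $V,W$ are arbitrary fillings of a common Young diagram $\mu$ by $1,\dots,n$;
\item[(ii)] $\kappa=(\kappa^1,\kappa^2)$ is an arbitrary pair of functions $\mu\to\mathbb N_0$;
\item[(iii)] the contents of $V$ and $W$ record the indices $i$ and $j$ of $M$, and
\begin{align*}
\sum k\,M_{i,j}(k,l)&=\maj(V)+\maj(W)+\sum_{z\in\mu}\bigl((\arm(z)+1)\kappa^1(z)+\arm(z)\kappa^2(z)\bigr),\\
\sum l\,M_{i,j}(k,l)&=\coinv(V)+\coinv^*(W)+\sum_{z\in\mu}\bigl(\leg(z)\kappa^1(z)+(\leg(z)+1)\kappa^2(z)\bigr).
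\end{align*}
\end{enumerate}
The map and its inverse are computable in time polynomial in $n$, $|\mu|$ and the two sums in \textup{(iii)}.
\end{theorem}

Call an array \emph{flat} if it is supported on $l=0$. Flat arrays form the domain of $\tilde\Upsilon$.

\begin{theorem}[Theorem \ref{thm:greene} in the text]
If $M$ is flat and $\Upsilon_{q,t}(M)$ has shape $\mu$, then $\mu_1+\dots+\mu_m$ is the largest total of $M$ on a union of $m$ up-right paths of the twisted cylinder. In particular $\Upsilon_{q,t}(M)$ and $\tilde\Upsilon(M)$ have the same shape.
\end{theorem}

We do not claim that the fillings themselves agree with those of \cite{IMS}; see Section \ref{subs:ext}. As applications we obtain a bijective proof of \eqref{eq:cauchy} and an exact sampler for a family of Macdonald measures.

The proofs are elementary, but the construction was suggested by geometry. Mellit \cite{Mel} interpreted the two sides of \eqref{eq:cauchy} as two ways of counting parabolic bundles on $\mathbb P^1$ with a nilpotent endomorphism; see also \cite{CM}. Our lists of strings model torus fixed points of Quot schemes attached to that count, and a flip models a change of Bia\l ynicki-Birula decomposition. Section \ref{sec:lin} is a bijective counterpart of the product formulas for Poincar\'e polynomials in \cite{Str,Che}. Its use of a family of equidistributed statistics is in the spirit of \cite{LW}. The cyclic move in the example above is modeled on the Knop--Sahi recursion, as used in \cite{HHL08}. None of this geometry enters the arguments below.

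\subsection{Outline}
Section \ref{sec:prelim} fixes notation. Section \ref{sec:strings} introduces strings, their energy and the flip. Section \ref{sec:peel} matches lists of strings with arrays, and Section \ref{sec:lin} matches them with triples. The bijection is assembled in Section \ref{sec:bij}. Section \ref{sec:greene} treats Greene invariants and Section \ref{sec:sum} gives the applications.

\section{Preliminary notions}\label{sec:prelim}

\subsection{Arrays, fillings and riggings}
Fix the alphabet $\mathcal A_n=\{1,\dots,n\}$. An \emph{array} is a finitely supported family of integers $M_{i,j}(k,l)\ge0$, with $i,j\in\mathcal A_n$ and $k,l\in\mathbb N_0$. Its weight is
\[
\wt(M)=\prod(x_iy_jq^kt^l)^{M_{i,j}(k,l)}.
\]
The \emph{degrees} $(N,D,E)$ of a monomial are its total degree in $x$, its degree in $q$ and its degree in $t$.

The cells of a partition $\mu$ are the pairs $(i,r)$ with $1\le r\le\mu_i$. We put $\arm(i,r)=\mu_i-r$ and $\leg(i,r)=\mu_r'-i$. A \emph{filling} is any map $V:\mu\to\mathcal A_n$, and by convention $V(i,0)=n$. For letters $e,f,g$ let
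\[
\epsilon(e,f,g)=1-\one[f>e]-\one[g>f]+\one[g>e].
\]
This is $1$ if $f$ is met when descending cyclically from $e$ to $g$, endpoints included, and $0$ otherwise. Define
\begin{align*}
\maj(V)&=\sum_{(i,r)\in\mu}\one[V(i,r)>V(i,r-1)]\,(\arm(i,r)+1),\\
\coinv(V)&=\sum_{i<j}\sum_{r=1}^{\mu_j}\epsilon\bigl(V(i,r-1),V(j,r),V(i,r)\bigr).
\end{align*}
The statistic $\coinv^*(V)$ is given by the same sum, except that when $\mu_i>\mu_j$ the summand is $\epsilon(V(i,r),V(j,r),V(i,r+1))$.

\begin{proposition}[\cite{HHL05}, {\cite[Theorem 5.1.1]{HHL08}}]\label{prop:HHL}
Summing over all fillings of $\mu$,
\[
H_\mu(x;q,t)=\sum_Vq^{\maj(V)}t^{\coinv(V)}x^V=\sum_Wq^{\maj(W)}t^{\coinv^*(W)}x^W.
\]
\end{proposition}

The cited theorem expresses $\widetilde H_\mu$ as $\sum q^{\maj}t^{\inv}x^\sigma$ over the fillings of any rearrangement of $\mu$. There $\inv$ counts the inversions among $\mathsf n(\mu)$ triples. The two formulas above are the cases of the weakly increasing and the weakly decreasing rearrangement, rewritten using $H_\mu(x;q,t)=t^{\mathsf n(\mu)}\widetilde H_\mu(x;q,t^{-1})$.

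A \emph{rigging} of $\mu$ is a pair $\kappa=(\kappa^1,\kappa^2)$ of functions $\mu\to\mathbb N_0$. A \emph{triple} $(V,W;\kappa)$ of shape $\mu$ consists of two fillings and a rigging of $\mu$. Its weight is
\[
x^Vy^Wq^{\maj(V)+\maj(W)}t^{\coinv(V)+\coinv^*(W)}
\prod_{z\in\mu}\bigl(q^{\arm(z)+1}t^{\leg(z)}\bigr)^{\kappa^1(z)}\bigl(q^{\arm(z)}t^{\leg(z)+1}\bigr)^{\kappa^2(z)}.
\]

\subsection{The twisted cylinder}
Let $\mathbb L=\frac1n\mathbb Z$. The \emph{letter} of $e\in\mathbb L$ is $\bar e=n-n(e-\fl e)\in\mathcal A_n$. For $e,f,g\in\mathbb L$ we have
\begin{gather}
\fl{f-e}=\fl f-\fl e-\one[\bar f>\bar e],\label{eq:floor}\\
\fl{f-e}+\fl{g-f}+1=\fl{g-e}+\epsilon(\bar e,\bar f,\bar g).\label{eq:triple}
\end{gather}

Write the coordinates of $a\in\mathbb L^2$ as $u(a),w(a)$, and let $\tau$ be the translation by $(1,-1)$. The \emph{twisted cylinder} is $\Cy=\mathbb L^2/\langle\tau\rangle$. A point of $\Cy$ is determined by its two letters $i=\bar u$, $j=\bar w$ and its \emph{height} $k=\fl u+\fl w$. Its weight is $x_iy_jq^k$. For $a,b\in\Cy$ put
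\begin{equation}\label{eq:form}
\begin{split}
\langle a,b\rangle&=\fl{u(b)-u(a)}+\fl{w(b)-w(a)}+1\\
&=\sum_{p\in\mathbb Z}\bigl(1-\one[u(b)+p<u(a)]-\one[w(b)-p<w(a)]\bigr).
\end{split}
\end{equation}
The nonzero terms of this sum all have the same sign, which has two consequences.
\begin{itemize}
\item We have $\langle a,b\rangle\ge1$ if and only if some lift of $b$ is componentwise at least $a$. In this case we write $a\preceq b$. This is a partial order.
\item We have $\langle a,b\rangle<0$ if and only if some lift of $b$ is smaller than $a$ in both coordinates. In this case we say that $b$ is \emph{strictly below} $a$, and that $a$ is \emph{strictly above} $b$.
\end{itemize}
From the first line of \eqref{eq:form} we also get
\begin{equation}\label{eq:sym}
\langle a,b\rangle+\langle b,a\rangle=\one[\bar u(a)=\bar u(b)]+\one[\bar w(a)=\bar w(b)].
\end{equation}

Let $o=(0,0)$, and let $\Cy^+=\{a:a\succeq o\}$ be the set of points of non-negative height. Send the point $(i,j,k)$ to the face $(j,i-kn)$ of the cylinder of \cite{IMS}. Under this identification the chains of $\preceq$ are the subsets of up-right paths.

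\section{Strings, energy and flips}\label{sec:strings}

\subsection{Configurations of strings}

\begin{definition}
A \emph{string} is a componentwise weakly increasing sequence $a=(a_0,\dots,a_\ell)$ in $\mathbb L^2$, taken up to $\tau$. The point $a_0$ is its \emph{base}, the points $a_1,\dots,a_\ell$ are its \emph{beads}, and $\ell(a)=\ell$ is its \emph{length}. The string is \emph{empty} if $\ell=0$.

A \emph{frame} is a finite list of points of $\Cy^+$, possibly with repetitions, none of which is strictly below another. A \emph{configuration} on the frame $(b_1,\dots,b_m)$ is a list $C=(a^1,\dots,a^m)$ of strings with bases $b_1,\dots,b_m$.
\end{definition}

For $r\ge1$, the $r$-th beads of the strings form the $r$-th \emph{layer}. The \emph{profile} of $C$ records, for each layer, the multiset of first letters, the multiset of second letters and the sum of the heights. The \emph{shape} of $C$ is the partition formed by the lengths of its strings. It is determined by the profile.

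In all sums over $r$ we omit the terms that mention a nonexistent entry. The \emph{energy} of $C$ is
\begin{equation}\label{eq:energy}
\En(C)=\sum_i\sum_{r\ge1}\fl{w(a^i_r)-w(a^i_{r-1})}
+\sum_{i<j}\sum_{r\ge1}\bigl(\langle a^j_{r-1},a^i_r\rangle+\langle a^i_r,a^j_r\rangle\bigr).
\end{equation}
The weight $\wt(C)$ is $t^{\En(C)}$ times the product of the weights of the beads.

We now split the energy into local terms. For weakly increasing sequences $e=(e_0,\dots,e_{\ell(e)})$ and $f=(f_0,\dots,f_{\ell(f)})$ let
\[
U(e,f)=\sum_{r\ge1}\bigl(\one[e_r<f_r]-\one[e_r<f_{r-1}]\bigr).
\]
Fix lifts of the bases to $\mathbb L^2$. For strings $a,b$ and $p\in\mathbb Z$ put
\[
T(a,b)=U(u(a),u(b))+U(w(a),w(b))+\one[\ell(a)>\ell(b)],\qquad T_p(a,b)=T(\tau^pa,b).
\]
Then $T_p(a,b)=0$ whenever $|p|$ exceeds all differences of coordinates. Let $Z^u$ be the number of pairs of beads of $C$ that lie in the same layer and have the same first letter. Define $Z^w$ likewise with second letters.

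\begin{lemma}
We have
\begin{equation}\label{eq:energyT}
\En(C)=Z^u+Z^w+\sum_i\sum_{p>0}T_p(a^i,a^i)+\sum_{i<j}\sum_{p\in\mathbb Z}T_p(a^i,a^j).
\end{equation}
\end{lemma}
\begin{proof}
For $p>0$ we have $T_p(a,a)=\sum_r\one[w(a_r)-w(a_{r-1})\ge p]$. This accounts for the first sum in \eqref{eq:energy}. By \eqref{eq:form},
\begin{equation}\label{eq:sumT}
\sum_{p\in\mathbb Z}T_p(a,b)=\sum_{r\ge1}\bigl(\langle b_{r-1},a_r\rangle-\langle b_r,a_r\rangle\bigr).
\end{equation}
Now use \eqref{eq:sym} to trade $-\langle b_r,a_r\rangle$ for $\langle a_r,b_r\rangle$.
\end{proof}

\subsection{The flip}

Let $e,f$ be weakly increasing sequences and let $\ell=\min(\ell(e),\ell(f))$. We define a graph $G(e,f)$.
\begin{itemize}
\item Each $r\in\{0,\dots,\ell\}$ with $e_r\ne f_r$ is a vertex. It is \emph{owned} by the sequence with the smaller $r$-th entry. The vertex $0$, if present, is called a \emph{root}.
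\item If $\ell(e)\ne\ell(f)$ there is one more vertex $\ell+1$, called the \emph{tail}. It is owned by the longer sequence.
\item We join $r-1$ to $r$ if $e_r<f_{r-1}$ or $f_r<e_{r-1}$.
\end{itemize}
If $e_r<f_{r-1}$, then monotonicity shows that $r-1$ and $r$ are both vertices owned by $e$. So the edges are well defined, and each connected component has a single owner. An edge is present exactly when some entry of index $r$ is smaller than some entry of index $r-1$. Hence the graph, without its owners, depends only on the multisets $\{e_r,f_r\}$.

For two lifted strings $a,b$, let $G(a,b)$ be the union of $G(u(a),u(b))$ and $G(w(a),w(b))$, with the two tails identified. Every component of any of these graphs is a path.

To \emph{switch} a component, we exchange the two entries at each of its vertices other than the tail. If the component contains the tail, we also transfer everything of index greater than $\ell$ to the other sequence or string. Switching preserves monotonicity. Indeed, consecutive indices joined by an edge are switched together, and in the absence of an edge every entry of index $r$ is at least every entry of index $r-1$. Switching preserves the graph and changes the owner of that one component.

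\begin{lemma}\label{lem:flip}
\leavevmode
\begin{enumerate}
\item[(a)] Let $a,b$ be lifted strings such that neither base is smaller than the other in both coordinates. Call a component of $G(a,b)$ \emph{free} if it contains no root. Then $T(a,b)$ is the number of free components owned by $a$.
\item[(b)] Let $e,f$ be sequences such that, if their lengths differ, the longer one does not start below the shorter one. Call a component of $G(e,f)$ \emph{free} if it contains neither the root nor the tail. Then $U(e,f)$ is the number of free components owned by $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
By definition, $U(e,f)$ is the number of vertices owned by $e$, other than the root and the tail, minus the number of edges between vertices owned by $e$. A path has one more vertex than it has edges. So $U(e,f)$ is the sum of $1-\#\text{roots}-\#\text{tails}$ over the components owned by $e$. In case (b) the root and the tail have different owners, so no component contains both. This proves (b).

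In $T(a,b)$ the term $\one[\ell(a)>\ell(b)]$ counts the tail. So $T(a,b)$ is the sum of $1-\#\text{roots}$ over the components owned by $a$. If a component contained both roots, the base of its owner would be smaller in both coordinates. This is excluded, which proves (a).
\end{proof}

\begin{definition}
In either case of Lemma \ref{lem:flip}, the \emph{flip} switches all free components.
\end{definition}

The flip is an involution. It fixes the entries of index $0$, and it preserves the multiset of values of each coordinate at each index. In case (a) it exchanges $T(a,b)$ with $T(b,a)$. In case (b) it exchanges $U(e,f)$ with $U(f,e)$ and preserves both lengths.

\begin{example}
Take $a=((0,1),(0,2),(3,5),(4,6))$ and $b=((1,0),(2,4),(5,4))$. The string $a$ owns two free components. One consists of the $u$-vertex $2$ and the tail, and the other is the $w$-vertex $1$. The string $b$ owns one free component, the $w$-vertex $2$. The flip gives
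\[
a'=((0,1),(0,4),(5,4)),\qquad b'=((1,0),(2,2),(3,5),(4,6)).
\]
\end{example}

\subsection{Wall crossing}

Fix a frame of length $m$ and lifts of its points. The hyperplanes $s_i-s_j=p$ in $\mathbb R^m$, with $i\ne j$ and $p\in\mathbb Z$, are called \emph{walls}. They cut $\mathbb R^m$ into \emph{chambers}. For $s$ in a chamber put
\[
\En_s(C)=Z^u+Z^w+\sum_{i,j}\ \sum_{p>s_i-s_j}T_p(a^i,a^j).
\]
Since the bases form a frame, Lemma \ref{lem:flip}(a) shows that every term is non-negative.

There are finitely many configurations on our frame with a given number of beads and a given total height. On this set all $T_p$ vanish for $|p|>R$, for some $R$. By \eqref{eq:energyT}, $\En_s=\En$ as soon as $s_{i+1}-s_i>R$ for all $i$.

\begin{proposition}\label{prop:wall}
Let $s,s'$ lie in adjacent chambers, separated by the wall $s_i-s_j=p$. Let $C'$ be obtained from $C$ by flipping the pair $(\tau^pa^i,a^j)$ and translating the first string back. Then $C\mapsto C'$ is an involution that preserves the profile, and $\En_{s'}(C')=\En_s(C)$. If $|p|>R$ it is the identity.
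\end{proposition}
\begin{proof}
The profile is preserved because $\tau$ preserves letters and heights. Replacing $a^i$ by $\tau^pa^i$ and $s_i$ by $s_i-p$ leaves $\En_s$ unchanged. So we may assume that $p=0$, $s_i<s_j$ and $s_i'>s_j'$. Then
\[
\En_s=T(a^i,a^j)+\mathcal R,\qquad \En_{s'}=T(a^j,a^i)+\mathcal R
\]
with the same remainder $\mathcal R$. It suffices to show that the flip preserves $\mathcal R$.

Since the chambers are adjacent, no integer separates $s_i-s_h$ from $s_j-s_h$ when $h\neq i,j$. Therefore $\mathcal R$ consists of $Z^u+Z^w$, of terms involving neither string, and of sums of the three forms
\[
\sum_{a}T_{p'}(a,a^h),\qquad\sum_aT_{p'}(a^h,a),\qquad\sum_{a,b}T_{p'}(a,b),
\]
where $a,b$ run over $\{a^i,a^j\}$. Each indicator in the definition of $T$ involves only first coordinates, only second coordinates, or only lengths. So each of these sums depends on $a^i,a^j$ only through the multisets that the flip preserves.

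Finally, if $|p|>R$ there are no free components, by Lemma \ref{lem:flip}.
\end{proof}

\subsection{Three moves}

\begin{proposition}\label{prop:moves}
The following maps are bijections.
\begin{enumerate}
\item[(S)] The \emph{swap} maps configurations on a frame to configurations on the frame with $b_i$ and $b_{i+1}$ exchanged. It changes only these two strings. It preserves their joint profile and the energy.
\item[(D)] The \emph{deletion} removes the first string. It maps configurations on $(b_1,\dots,b_m)$ whose first string is empty to configurations on $(b_2,\dots,b_m)$. It preserves the energy.
\item[(R)] The \emph{rotation} applies when the first bead of $a^1$ equals its base. It removes this bead and moves the string to the end of the list. It maps onto all configurations on $(b_2,\dots,b_m,b_1)$ and lowers the energy by $\sum_{j\ge2}\langle b_j,b_1\rangle$.
\end{enumerate}
\end{proposition}
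\begin{proof}
For (S), start from an increasing $s$ with $s_{i+1}-s_i>R$ and with all other gaps much larger. Increase $s_i$ until $s_i-s_{i+1}>R$, applying Proposition \ref{prop:wall} at each wall. Then exchange the two positions in the list. In other words, flip $(\tau^pa^i,a^{i+1})$ for $p=-R,\dots,R$ in turn.

For (D), note that the first base does not occur in \eqref{eq:energy} when its string is empty.

For (R), let $\tilde a_r=a^1_{r+1}$. After the move, the pair $(a^j,\tilde a)$ contributes
\[
\sum_{r\ge1}\bigl(\langle a^1_r,a^j_r\rangle+\langle a^j_r,a^1_{r+1}\rangle\bigr).
\]
This is the earlier contribution of $(a^1,a^j)$ minus $\langle a^j_0,a^1_1\rangle=\langle b_j,b_1\rangle$. No other contribution changes.
\end{proof}

To \emph{reorder} a frame means to apply a fixed sequence of swaps.

\section{From configurations to arrays}\label{sec:peel}

Fix $N\ge1$, $E\ge0$ and $K\ge N+E$. In this section a configuration is \emph{bounded} if it has at most $N$ beads and energy at most $E$. We write $c^K$ for $K$ copies of a point $c$.

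\begin{lemma}\label{lem:bound}
In a bounded configuration, the first bead of the first string cannot be $\succeq$ $K$ of the other bases. In particular, the first string is empty if its base is $\succeq$ $K$ of the other bases.
\end{lemma}
\begin{proof}
Suppose otherwise. At most $N-1$ other strings are nonempty, so at least $K-N+1$ of these bases $b_j$ carry empty strings. By \eqref{eq:sumT}, each of them contributes $\langle b_j,a^1_1\rangle\ge1$ to \eqref{eq:energyT}. All other terms of \eqref{eq:energyT} are non-negative. Hence $\En\ge K-N+1>E$, a contradiction.
\end{proof}

A \emph{filter} is a nonempty upper set $\Fi\subseteq\Cy^+$. It has finite complement in $\Cy^+$. It has at most $n$ minimal points, because points with the same first letter are comparable.

Enumerate $\Cy^+$ by increasing height, then by decreasing first letter, then by decreasing second letter. This enumeration is a linear extension of $\preceq$. Let $B(\Fi)$ list each minimal point of $\Fi$ exactly $K$ times, in this order. For instance $B(\Cy^+)=o^K$.

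\begin{lemma}\label{lem:frame}
Let $\Fi'$ be obtained from a filter $\Fi$ by removing some minimal points. Then any list of points of $\min\Fi\cup\min\Fi'$ is a frame.
\end{lemma}
\begin{proof}
Suppose that $b$ is strictly above $a\in\Fi$. Then $a\prec a+(\frac1n,0)\prec b$, and the middle point lies in $\Fi'$. So $b$ is minimal in neither filter.
\end{proof}

Let $c$ be minimal in $\Fi$ and let $\Fi'=\Fi\setminus\{c\}$. Put $B_l=(c^{\,l+1},B(\Fi'))$ for $-1\le l<K$. We \emph{peel} $c$ from a bounded configuration on $B(\Fi)$ as follows.
\begin{enumerate}
\item For each point of $\min\Fi'\setminus\min\Fi$, put $K$ empty strings with that base in front. Reorder the frame into $B_{K-1}$.
\item Suppose the frame is $B_l$ with $l\ge0$. If the first string is empty, delete it, so that the frame becomes $B_{l-1}$. Otherwise rotate, \emph{record} the pair $(c,l)$, and swap the last string back to the front.
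\item Repeat step (2) until the frame is $B_{-1}=B(\Fi')$.
\end{enumerate}
A record $(c,l)$ has weight $t^l\,\wt(c)$.

\begin{proposition}\label{prop:peel}
Peeling is a weight preserving bijection between the following two sets:
\begin{itemize}
\item bounded configurations on $B(\Fi)$;
\item pairs formed by a configuration on $B(\Fi')$ and a multiset of records $(c,l)$, whose total weight has $x$-degree at most $N$ and $t$-degree at most $E$.
\end{itemize}
\end{proposition}
\begin{proof}
All lists of bases that occur are frames, by Lemma \ref{lem:frame}. The new bases in step (1) are $\succeq c$, and $c$ occurs $K$ times behind them. By Lemma \ref{lem:bound}, their strings are empty in every bounded configuration on the enlarged frame. So step (1) is a bijection.

Consider step (2), and suppose the first string is nonempty. Its first bead is $\succeq c$. By Lemma \ref{lem:bound} this bead is not in $\Fi'$, so it equals $c$ and the rotation applies. For $b\in\min\Fi'$ we have $\langle b,c\rangle\ge0$ and $b\not\preceq c$, so $\langle b,c\rangle=0$. Also $\langle c,c\rangle=1$. Thus the rotation removes a bead $c$ and lowers the energy by exactly $l$.

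By Proposition \ref{prop:moves}, step (2) therefore matches the bounded configurations on $B_l$ with a disjoint union of two sets. The first is the set of bounded configurations on $B_{l-1}$. The second is the set of configurations on $B_l$ with at most $N-1$ beads and energy at most $E-l$. Iterating proves the claim. Every record allowed by the bound can occur, since $l\le E<K$.
\end{proof}

\begin{theorem}\label{thm:arrays}
Let $K\ge N+E$. There is a weight preserving bijection between configurations on $o^K$ and arrays, both with weight of degrees $(N,D,E)$.
\end{theorem}
\begin{proof}
Peel all points of height at most $D$, in the order of the enumeration. Let $M_{i,j}(k,l)$ be the number of records $((i,j,k),l)$. Any remaining bead would have height greater than $D$, so all remaining strings are empty. Conversely, an array of degrees $(N,D,E)$ is supported on $k\le D$. The theorem follows from Proposition \ref{prop:peel}.
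\end{proof}

Read backward, this is an insertion algorithm. To insert the entry $(c,l)$, we swap the first string to the end of the list and undo a rotation. When $n=1$ and $D=0$, swaps do not alter the list of lengths of the strings based at $o$, and we recover the rule of Section \ref{subs:example}.

\section{Linearization of the energy}\label{sec:lin}

We now use wall crossing to make the energy a linear function of the winding numbers of the strings.

\begin{theorem}\label{thm:triples}
Let $K\ge N+E$. There is a bijection, preserving weight and shape, between configurations on $o^K$ and triples $(V,W;\kappa)$, both with weight of degrees $(N,D,E)$.
\end{theorem}

We lift all bases to $(0,0)$. The proof relies on the following computation.

\begin{lemma}\label{lem:pair}
Let $e,f$ be weakly increasing sequences in $\mathbb L$ with $e_0=f_0=0$. Let $z$ be the number of $r\ge1$ with $\bar e_r=\bar f_r$. If $\ell(e)\le\ell(f)$, then
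\begin{equation}\label{eq:A}
z+\sum_{p\in\mathbb Z}U(e+p,f)=\sum_{r=1}^{\ell(e)}\bigl(\fl{f_r-f_{r-1}}+\epsilon(\bar f_{r-1},\bar e_r,\bar f_r)\bigr).
\end{equation}
If $\ell(e)>\ell(f)$, then
\begin{equation}\label{eq:B}
z+\sum_{p\in\mathbb Z}\bigl(U(e-p,f)+\one[p>0]\bigr)
=\fl{e_1}+\sum_{r=1}^{\ell(f)}\bigl(\fl{e_{r+1}-e_r}+\epsilon(\bar e_r,\bar f_r,\bar e_{r+1})\bigr).
\end{equation}
\end{lemma}
\begin{proof}
An index $r\le\min(\ell(e),\ell(f))$ contributes $\fl{e_r-f_{r-1}}-\fl{e_r-f_r}$ to the sum over $p$. Adding its contribution to $z$, we get $\fl{e_r-f_{r-1}}+\fl{f_r-e_r}+1$. In the second case the index $r=\ell(f)+1$, together with the indicators, contributes
\[
\sum_p\bigl(\one[p>0]-\one[p>e_r-f_{r-1}]\bigr)=\fl{e_r-f_{r-1}}.
\]
Both formulas now follow from \eqref{eq:triple}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triples}]
Each path in $\mathbb R^K$ below is a segment, perturbed in a fixed way so that it meets one wall at a time.

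\emph{Step 1: separating the coordinates.} Move $s$ from a point where $\En_s=\En$ to a point $s^0$ with $s^0_1<\dots<s^0_K<s^0_1+1$. Apply Proposition \ref{prop:wall} at each wall. For the resulting configuration put $\alpha_i=\ell(a^i)$, $u^i=u(a^i)$ and $w^i=w(a^i)$.

At $s^0$ we count all terms with $p>0$, and the terms with $p=0$ and $i<j$. Hence
\begin{equation}\label{eq:split}
\En_{s^0}=\inv(\alpha)+\En^u_{s^0}+\En^w_{s^0},
\end{equation}
where $\inv(\alpha)=\#\{i<j:\alpha_i>\alpha_j\}$ and
\begin{align*}
\En^u_s&=Z^u+\sum_{i,j}\sum_{p>s_i-s_j}U(u^i+p,u^j),\\
\En^w_s&=Z^w+\sum_{i,j}\sum_{p>s_i-s_j}\bigl(U(w^i-p,w^j)+\one[\alpha_i>\alpha_j,\ p>0]\bigr).
\end{align*}
The summands vanish for large $p$. Given $\alpha$, the families $(u^i)$ and $(w^i)$ are independent of each other. Each is an arbitrary family of weakly increasing sequences starting at $0$, with lengths $\alpha$.

\emph{Step 2: sorting each coordinate.} Let $s^u$ have widely separated entries that increase with the lexicographic order of the pairs $(\alpha_i,i)$. Let $s^w$ do the same for the pairs $(-\alpha_i,i)$.

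On the path from $s^0$ to $s^u$ we have $s_i-s_j>-1$ whenever $\alpha_i>\alpha_j$. So any wall $s_i-s_j=p$ crossed by such a pair has $p\ge0$, and Lemma \ref{lem:flip}(b) applies to $(u^i+p,u^j)$. For pairs of equal length it always applies. At each wall, flip this pair and translate back. Crossing the wall interchanges $U(u^i+p,u^j)$ and $U(u^j,u^i+p)$ in $\En^u_s$. The other terms group into sums preserved by the flip, as in the proof of Proposition \ref{prop:wall}. We obtain a bijection on the families $(u^i)$ that turns $\En^u_{s^0}$ into $\En^u_{s^u}$.

On the path from $s^0$ to $s^w$ we have $s_i-s_j<1$ whenever $\alpha_i>\alpha_j$. So the walls crossed by such a pair have $p\le0$. Lemma \ref{lem:flip}(b) applies to $(w^i-p,w^j)$, and the set of indicator terms never changes. For large shifts the individual terms depend only on $\alpha$, so the same grouping is valid. We obtain a bijection on the families $(w^i)$ that turns $\En^w_{s^0}$ into $\En^w_{s^w}$.

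Both bijections preserve $\alpha$ and the profile.

\emph{Step 3: reading the fillings.} Let $\mu$ be the shape. Assign the nonempty strings to the rows $1,2,\dots$ of $\mu$ in decreasing lexicographic order of $(\alpha_i,i)$. From now on $i$ denotes a row, and $u_{i,r},w_{i,r}$ denote the coordinates of its $r$-th bead. Put
\[
V(i,r)=\bar u_{i,r},\quad W(i,r)=\bar w_{i,r},\quad
\delta^u(i,r)=\fl{u_{i,r}-u_{i,r-1}},\quad\delta^w(i,r)=\fl{w_{i,r}-w_{i,r-1}}.
\]
The families $u,w$ correspond bijectively to arbitrary fillings $V,W$ together with arbitrary functions $\delta^u,\delta^w:\mu\to\mathbb N_0$. By \eqref{eq:floor}, the total height is
\begin{equation}\label{eq:height}
\maj(V)+\maj(W)+\sum_{z\in\mu}(\arm(z)+1)\bigl(\delta^u(z)+\delta^w(z)\bigr).
\end{equation}

In $\En^u_{s^u}$ the diagonal terms vanish. Each pair of rows $i<j$ contributes \eqref{eq:A}, with $f$ the row $i$. Therefore
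\begin{equation}\label{eq:Eu}
\En^u_{s^u}=\coinv(V)+\sum_{z\in\mu}\leg(z)\,\delta^u(z).
\end{equation}

In $\En^w_{s^w}$ the diagonal terms give $\sum_z\delta^w(z)$. A pair of rows $i<j$ of equal length contributes \eqref{eq:A}, with $f$ the row $i$. A row $i$ and a shorter string, possibly empty, contribute \eqref{eq:B}, with $e$ the row $i$. For $r\ge2$ the coefficient of $\delta^w(i,r)$ is thus $1+\#\{j>i:\mu_j\ge r-1\}$. For $r=1$ it is $1+K-i$. Hence
\begin{equation}\label{eq:Ew}
\En^w_{s^w}=\coinv^*(W)+\sum_{(i,r)\in\mu,\ r\ge2}(\leg(i,r-1)+1)\,\delta^w(i,r)+\sum_i(K-i+1)\,\delta^w(i,1).
\end{equation}
All terms of \eqref{eq:Eu} and \eqref{eq:Ew} are non-negative, and $K-i+1>E$. So total energy $E$ forces $\delta^w(i,1)=0$ for every row $i$.

\emph{Step 4: reading the rigging.} Set $\kappa^1=\delta^u$, and set $\kappa^2(i,r)=\delta^w(i,r+1)$ for $r<\mu_i$. It remains to encode $\alpha$ in the values $\kappa^2(i,\mu_i)$.

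Let $\pi_i$ be the number of shorter strings that stand to the right of the string assigned to row $i$. Then $\inv(\alpha)=\sum_i\pi_i$, and $\pi_i$ increases weakly with $i$ among rows of equal length. These numbers determine $\alpha$, by inserting the strings in order of increasing length. The only other constraint is that $\pi_i$ is at most the number of shorter strings. That number is at least $K-N\ge E$, so the constraint is automatic when $\inv(\alpha)\le E$. Set
\[
\kappa^2(i,\mu_i)=\begin{cases}\pi_i-\pi_{i-1}&\text{if }i>1\text{ and }\mu_{i-1}=\mu_i,\\ \pi_i&\text{otherwise.}\end{cases}
\]
Then $\inv(\alpha)=\sum_i(\leg(i,\mu_i)+1)\,\kappa^2(i,\mu_i)$.

Together with \eqref{eq:split}--\eqref{eq:Ew}, this shows that $(V,W;\kappa)$ has the weight of the original configuration. Every step is reversible on the objects of degrees $(N,D,E)$.
\end{proof}

\section{The bijection $\Upsilon_{q,t}$}\label{sec:bij}

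\subsection{Construction}
Let $M\ne0$ be an array of degrees $(N,D,E)$ and put $K=N+E$. Let $C$ be the configuration on $o^K$ given by Theorem \ref{thm:arrays}. Define $\Upsilon_{q,t}(M)$ to be the triple attached to $C$ by Theorem \ref{thm:triples}. The zero array is sent to the empty triple.

\begin{theorem}\label{thm:main}
The map $\Upsilon_{q,t}$ is a weight preserving bijection from arrays to triples. The map and its inverse are computable in time polynomial in $n,N,D,E$.
\end{theorem}
\begin{proof}
The degrees, and hence $K$, can be read from either side. So the first claim follows from Theorems \ref{thm:arrays} and \ref{thm:triples}.

For the second claim, note that all bases used have height at most $D+2$. With suitable lifts we may therefore take $R=D+3$. A flip needs one pass along two strings, and a swap consists of $2R+1$ flips. We peel $n^2(D+1)$ points, and each peeling reorders at most $N+1$ frames of length $O(nK)$. Each of the three paths in Section \ref{sec:lin} crosses $O(K^2R)$ walls with $|p|\le R$. The other walls act trivially.
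\end{proof}

Comparing the exponents of $x,y,q,t$ gives Theorem \ref{thm:intro}.

\begin{example}
The array of Section \ref{subs:example} has $N=4$ and $E=5$. Its image has shape $(3,1)$ and constant fillings, with $\coinv(V)=\coinv^*(W)=1$. The only nonzero value of the rigging is $\kappa^2(1,3)=3$.
\end{example}

\subsection{Extensions and limitations}\label{subs:ext}
Since contents are preserved, the bijection restricts to two alphabets of different sizes. It also restricts to the arrays supported on $l=0$ and to those supported on $k=0$. These restrictions prove the Cauchy identities of \cite{IMS} and \cite{IMSS} respectively.

Our map depends on the fixed choices of reorderings and paths, and any choice works. We have not proved that its restrictions coincide with the maps of \cite{IMS,IMSS}, beyond the equality of shapes in the next section. Nor have we proved a symmetry under transposition of $M$. Such a symmetry would be needed to deduce two-parameter Littlewood identities.

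\section{Greene invariants}\label{sec:greene}

We view a flat array $M$ as a finite multiset in $\Cy^+$. We order it by $\preceq$, with the copies of a repeated point forming a chain. Its \emph{Greene invariant} is the partition $\mu^{\mathrm G}(M)$ whose first $m$ parts sum to the largest size of a union of $m$ chains.

\begin{theorem}\label{thm:greene}
For every flat array $M$, the shape of $\Upsilon_{q,t}(M)$ is $\mu^{\mathrm G}(M)$.
\end{theorem}

The proof uses two known results.
\begin{enumerate}
\item[(F)] Fomin's recursion \cite[Theorem 2.3]{BF}, applied to the dual poset. Let $c_1,\dots,c_m$ be the distinct minimal points of $M$. If the partitions $\mu^{\mathrm G}(M-c_i)$ are all equal, then $\mu^{\mathrm G}(M)$ is obtained from them by adding a cell in row $m$. Otherwise $\mu^{\mathrm G}(M)$ is their union.
\item[(I)] The shape of $\tilde\Upsilon(M)$ is $\mu^{\mathrm G}(M)$. Consequently, the generating function of the flat arrays with Greene invariant $\mu$ is the $\mu$-th term of \eqref{eq:qW}. See \cite[Theorems 1.2 and 1.4, Corollary 8.2]{IMS}.
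\end{enumerate}

\subsection{Ground states}
A \emph{ground state} is a configuration of energy $0$. We use Section \ref{sec:peel} with $E=0$ and with $K$ at least the number of beads.

Suppose that the frame of a ground state generates the filter $\Fi$, and let $\Gi\supseteq\Fi$ be another filter. We can \emph{transport} the ground state to $B(\Gi)$ as follows. Put empty strings with bases $B(\Fi)$ in front, then bring the old bases to the front and delete them. Next enlarge the filter one point $c$ at a time. At each stage, put $K$ empty strings with base $c$ in front, then bring the bases that are no longer minimal to the front and delete them. Finally, reorder.

The lists that occur are frames by Lemma \ref{lem:frame}, and the deleted strings are empty by Lemma \ref{lem:bound}. So transport is an injection on ground states, and it preserves the profile.

\begin{lemma}\label{lem:unique}
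\leavevmode
\begin{enumerate}
\item[(a)] A ground state is determined by its frame and its profile.
\item[(b)] Suppose that the last base of a ground state is $c$ and that no other base is $\preceq c$. Then the last string depends only on $c$ and on the profile.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By transport we may assume that the frame is $o^K$. Suppose $i<j$ and $\ell(a^i)>\ell(a^j)$. Then $G(a^i,a^j)$ has no root, and $a^i$ owns the tail. So $T_0(a^i,a^j)\ge1$, which is impossible. Hence the lengths increase weakly along the list.

Define $V,W,\delta^u,\delta^w$ from the strings as in Step 3 of Section \ref{sec:lin}. Applying \eqref{eq:A} to both coordinates in \eqref{eq:energyT} gives
\[
\En=\coinv(V)+\coinv(W)+\sum_z\bigl(\leg(z)\,\delta^u(z)+(\leg(z)+1)\,\delta^w(z)\bigr).
\]
Thus $\delta^w=0$, and $\delta^u$ vanishes outside the lowest cell of each column.

The condition $\coinv(V)=0$ says that $V(i,r)$ is the first of the letters $V(j,r)$, $j\ge i$, met when descending cyclically from $V(i,r-1)$. So $V$ is determined by the contents of its columns. The same holds for $W$. The remaining values of $\delta^u$ are then determined, column after column, by the total heights of the layers.

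(b) Put two empty strings in front, with bases $c+(\frac1n,0)$ and $c+(0,\frac1n)$. A point strictly above one of these is strictly above $c$, and a point strictly below one of them is $\preceq c$. So we still have a frame.

The bases other than the last now generate a filter that lies between $\{a:a\succ c\}$ and $\Gi=\{a\in\Cy^+:a\not\preceq c\}$. A minimal point of any filter between these two is neither strictly above nor strictly below $c$. We can therefore transport the other strings to $B(\Gi)$ while leaving the last string untouched. Now apply (a) to the frame $(B(\Gi),c)$.
\end{proof}

\subsection{Insertion into profiles}
Let $\Pi$ be the profile of a ground state as in Lemma \ref{lem:unique}(b). Every other base $b$ has $\langle b,c\rangle=0$, so undoing a rotation produces another ground state. By the lemma, its profile depends only on $c$ and $\Pi$. We denote it by $c*\Pi$. The shape of $c*\Pi$ is obtained from that of $\Pi$ by lengthening one row, whose length was that of the last string.

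\begin{proposition}\label{prop:insert}
To each finite multiset $M$ in $\Cy^+$ one can attach a profile $\Pi(M)$, with $\Pi(\varnothing)$ empty, so that the following hold.
\begin{enumerate}
\item[(i)] For every filter $\Fi$ containing $M$, there is a ground state on $B(\Fi)$ with profile $\Pi(M)$.
\item[(ii)] $\Pi(M)=c*\Pi(M-c)$ for every minimal point $c$ of $M$.
\item[(iii)] Suppose that $M$ has $m$ distinct minimal points $c_i$, and that all $\Pi(M-c_i)$ have the same shape. Then the additional cell of the shape of $\Pi(M)$ lies in a row of index at least $m$.
\end{enumerate}
\end{proposition}
\begin{proof}
We argue by induction on $|M|$. Let $\Fi$ be the filter generated by $M$. Put $\Fi'=\Fi\setminus\{c_1,\dots,c_m\}$ and $M'=M-c_1-\dots-c_m$. Take a ground state on $B(\Fi)$ with profile $\Pi(M')$, and put empty strings with bases $B(\Fi')$ in front.

If some $c_i$ occurs more than once in the frame, bring one copy to the front. Its string is empty. Otherwise its first bead would be $c_i$ by Lemma \ref{lem:bound}, and a rotation would give a configuration of negative energy. Delete this string and repeat. After reordering we reach a ground state $C$ on $(B(\Fi'),c_1,\dots,c_m)$ with profile $\Pi(M')$.

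Reorder the last $m$ strings of $C$ by a permutation $\sigma$ and undo $m$ rotations. The result is a ground state with profile
\[
c_{\sigma(1)}*\cdots*c_{\sigma(m)}*\Pi(M').
\]
By induction this equals $c_{\sigma(1)}*\Pi(M-c_{\sigma(1)})$. On the other hand, it arises from $\Pi(M')$ by moving the joint profile of the last $m$ strings one layer further and adding $c_1,\dots,c_m$ to the first layer. Swaps preserve this joint profile, so the result does not depend on $\sigma$. We call it $\Pi(M)$. Then (ii) holds, and (i) follows by transport.

For (iii), we first note that a string moving to the left in a swap of a ground state never gets longer. Indeed, just before each wall of the swap, the term $T_p(a^i,a^{i+1})$ is counted in $\En_s=0$. So it vanishes, and all free components belong to $a^{i+1}$. A tail can therefore pass only from $a^{i+1}$ to $a^i$.

Let $\beta_i$ be the length of the string based at $c_i$ after it has been moved to the first of the last $m$ positions of $C$. The shape of $\Pi(M)$ is obtained from that of $\Pi(M-c_i)$ by lengthening a row of length $\beta_i$. Under the hypothesis of (iii), all $\beta_i$ have a common value $\beta$. By the previous paragraph, each of the last $m$ strings of $C$ has length at least $\beta$. So the shape of $\Pi(M)$ has at least $m$ rows of length at least $\beta+1$. The additional cell is the lowest cell of column $\beta+1$, which proves (iii).
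\end{proof}

\subsection{Proof of Theorem \ref{thm:greene}}
For a flat array, every rotation undone in Theorem \ref{thm:arrays} has $l=0$. Each is thus an insertion $\Pi\mapsto c*\Pi$, where $c$ is minimal among the points inserted so far. All other moves preserve the profile. By Proposition \ref{prop:insert}(ii), the shape $\mu(M)$ of $\Upsilon_{q,t}(M)$ is the shape of $\Pi(M)$.

Assume that $\mu=\mu^{\mathrm G}$ on all flat arrays of size less than $N$, and let $|M|=N$. By Proposition \ref{prop:insert}(ii), $\mu(M)$ is obtained from each $\mu^{\mathrm G}(M-c_i)$ by adding one cell. If these partitions are not all equal, then $\mu(M)$ is their union, so $\mu(M)=\mu^{\mathrm G}(M)$ by (F). If they are all equal, we compare (F) with Proposition \ref{prop:insert}(iii). In both cases we get
\begin{equation}\label{eq:ineq}
\mathsf n(\mu(M))\ge\mathsf n(\mu^{\mathrm G}(M)),
\end{equation}
with equality only if $\mu(M)=\mu^{\mathrm G}(M)$.

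By Theorem \ref{thm:main} and Proposition \ref{prop:HHL}, the generating function of the flat arrays with $\mu(M)=\mu$ is the $\mu$-th term of \eqref{eq:cauchy} at $t=0$. This is the $\mu$-th term of \eqref{eq:qW}. By (I), the statistics $\mu$ and $\mu^{\mathrm G}$ therefore have the same distribution on the finite set of flat arrays of any given weight. Summing \eqref{eq:ineq} over this set shows that equality always holds. \qed

\section{Summation identities and sampling}\label{sec:sum}

\begin{theorem}
The map $\Upsilon_{q,t}$ gives a bijective proof of \eqref{eq:cauchy}, as an identity of formal power series in $x,y,q,t$.
\end{theorem}
\begin{proof}
The right hand side is the generating function of arrays. By Proposition \ref{prop:HHL}, the $\mu$-th term on the left is the generating function of triples of shape $\mu$, since summing over the rigging produces the hook product. Now apply Theorem \ref{thm:main}.
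\end{proof}

Since the shape of the triple is tracked, we also obtain a deterministic way of producing Macdonald measures from independent random variables. Let $P_\mu,Q_\mu$ be the Macdonald functions of \cite[Chapter VI]{Mac}.

\begin{corollary}
Let $q,t\in[0,1)$ and $x_i,y_j\ge0$, with $x_iy_j<1$ for all $i,j$. Let the $M_{i,j}(k,l)$ be independent geometric random variables with ratios $q^kt^lx_iy_j$. Then $M$ is almost surely finitely supported, and the probability that $\Upsilon_{q,t}(M)$ has shape $\mu$ is
\[
P_\mu\Bigl[\tfrac{X}{1-t};q,t\Bigr]\,Q_\mu\Bigl[\tfrac{Y}{1-t};q,t\Bigr]\prod_{i,j}\prod_{k,l\ge0}(1-q^kt^lx_iy_j).
\]
\end{corollary}
\begin{proof}
The ratios are summable, so the support is finite by the Borel--Cantelli lemma. The probability of a given array is its weight times the displayed product. By Theorem \ref{thm:main}, the arrays whose image has shape $\mu$ have total weight equal to the $\mu$-th term of \eqref{eq:cauchy}. This term equals $P_\mu[X/(1-t)]\,Q_\mu[Y/(1-t)]$, because $J_\mu$ is $P_\mu$ times one hook product and $Q_\mu$ times the other.
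\end{proof}

\end{document}
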